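\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\lie}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\med}{\operatorname{med}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Mean curvature flow through characteristic points]{Sub-Riemannian heat kernels and mean curvature flow through characteristic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every Carnot group the Bence-Merriman-Osher algorithm converges to the level set flow by horizontal mean curvature, for all continuous data having a limit at infinity. Characteristic points are allowed. In step two, bounded uniformly continuous data suffice. The proof also yields the comparison principle for semicontinuous viscosity solutions. For Lipschitz data (constant outside a compact set if the step exceeds two) the error after $j$ iterations is $O(1/\log j)$, and this order is optimal in the Heisenberg group. For graphs we remove, in every step, the periodicity assumption from the convergence theorem of Capogna, Citti and Senni Guidotti Magnani.
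\end{abstract}

\maketitle

\section{Introduction}

Horizontal mean curvature is undefined at the characteristic points of a hypersurface, and these points are the main obstacle in the theory of the corresponding flow. Capogna, Citti and Senni Guidotti Magnani \cite{CCS} proved that a sub-Riemannian version of the algorithm of \cite{MBO} converges for periodic graphs over Carnot groups. Such graphs have no characteristic points, and the case of general surfaces was left open.

This paper makes three contributions. We prove convergence of the algorithm for general level sets, together with the comparison principle that identifies the limit (Theorems \ref{COMP} and \ref{MAIN}). We determine the optimal order of convergence (Theorems \ref{MAIN} and \ref{SHARP}). Finally, we extend the theorem of \cite{CCS} to all bounded uniformly continuous graphs (Theorem \ref{GRAPH}).

\subsection{Carnot groups}
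Let $\G$ be a Carnot group of step $r$ and dimension $n$, with Lie algebra $\lie=V^1\oplus\dots\oplus V^r$. Fix an orthonormal basis $X_1,\dots,X_n$ adapted to the layers, with $X_1,\dots,X_m$ spanning $V^1$. We identify $\G$ with $\lie$ by the exponential map. We write $|x|$ for the Euclidean norm, $x^{(i)}$ for the component in $V^i$, and $\delta_s$ for the dilations. Thus $x^{-1}=-x$, and $xax^{-1}=\Ad_xa$ is linear in $a$. If $d(i)$ is the degree of $X_i$, set
\[
|x|_0^{2r!}=\sum_i|x_i|^{2r!/d(i)},\qquad \beta(x)=(1+|x|_0^{2r!})^{1/(2r!)}.
\]
The function $\beta$ is smooth and proper, and by homogeneity its first and second horizontal derivatives are bounded.

The horizontal gradient $\nabla_0u(x)$ and the symmetrized horizontal Hessian $\nabla_0^2u(x)$ are the gradient and Hessian at $0$ of $V^1\ni\xi\mapsto u(x\xi)$. For a symmetric matrix $S$ and $|\nu|\le1$ put $F(\nu,S)=\tr S-S\nu\cdot\nu$. The horizontal mean curvature flows of level sets and of graphs are described by
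\begin{align}
\p_tu&=F\big(\nabla_0u/|\nabla_0u|,\nabla_0^2u\big),\label{ls}\\
\p_tu&=F\big(\nabla_0u/\sqrt{1+|\nabla_0u|^2},\nabla_0^2u\big).\label{gr}
\end{align}

\begin{defin}\label{visc}
A bounded lower semicontinuous function $v$ on $\G\times[0,\infty)$ is a supersolution of \eqref{ls} if, whenever $\phi$ is smooth and $v-\phi$ has a local minimum at a point with $t>0$, at that point
\[
\p_t\phi\ge F(\nu,\nabla_0^2\phi).
\]
Here $\nu=\nabla_0\phi/|\nabla_0\phi|$ if $\nabla_0\phi\ne0$, and $\nu$ is some vector with $|\nu|\le1$ otherwise. For \eqref{gr} one takes $\nu=\nabla_0\phi/\sqrt{1+|\nabla_0\phi|^2}$. A function $u$ is a subsolution if $-u$ is a supersolution, and a solution if it is both.
\end{defin}

This is the definition of \cite{CC}, modelled on \cite{ES}, with continuity relaxed to semicontinuity. Requiring $|\nu|=1$ at singular points, as in \cite{CGG}, gives a smaller class.

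Existence for \eqref{ls} was studied in \cite{CC,DDR}; see also \cite{BFF} for the mean convex case. Comparison results appear in \cite{CC} for graphs and for data separated by a vertical cylinder, and in \cite{FLM} for axisymmetric solutions in the Heisenberg group $\mathbb H^1$; see also \cite{O} for boundary value problems in that group. The closest result to ours is that of Baspinar and Citti \cite{BC}. It concerns step two groups and the roto-translation group, and continuous solutions that are constant outside a compact set, under a more restrictive definition which prescribes the sub-Laplacian at singular points. For the usual definition, uniqueness is described as open in \cite{KLZZ}, even in $\mathbb H^1$.

We call $f$ \emph{uniformly continuous} if $\sup_x|f(xa)-f(x)|\to0$ as $a\to0$, and \emph{Lipschitz} if $|f(xa)-f(x)|\le L|a|$ for all $x,a$. Our classes of data are the following.
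\begin{itemize}
\item If $r\le2$, $\B$ consists of the bounded uniformly continuous functions, and $\B_0$ of the bounded Lipschitz functions.
\item If $r\ge3$, $\B$ consists of the continuous functions with a finite limit at infinity, and $\B_0$ of the Lipschitz functions that are constant outside a compact set.
\end{itemize}
By mollification, the smooth functions in $\B_0$ with bounded left-invariant derivatives are dense in $\B$ for the sup norm.

\subsection{Diffusion driven motion}
Let $\Delta_0=\sum_{i\le m}X_i^2$. One step of the algorithm diffuses a set $\Sigma$ for a time $h$ and then thresholds:
\[
\mathcal H(h)\Sigma=\{e^{h\Delta_0}\chi_\Sigma\ge1/2\}.
\]
It acts on continuous functions through $\{H(h)f\ge c\}=\mathcal H(h)\{f\ge c\}$, and we set $H(0)f=f$. Applied in $\G\times\R$ to the subgraph of $f$, it produces the subgraph of a function $H_{\rm gr}(h)f$. This is the operator studied in \cite{CCS}.

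In the Euclidean setting convergence is due to Evans \cite{E} and to Barles and Georgelin \cite{BG}, and rates for smooth flows are given in \cite{I,SY}. A variant of the algorithm is studied in \cite{BC2}. In $\mathbb H^1$, a related mean field model is expanded formally at non-characteristic points in \cite{CDDG}. A minimizing movement scheme is constructed in \cite{CNP}, where the identification of its limit is left open.

\subsection{Diffusion driven motion through characteristic points}
In Section 2 we estimate one step of the algorithm. In Section 3 we replace a supersolution by a smooth function which almost satisfies the equation at its contact points. Section 4 contains the geometric part of the argument and the proof of the following estimate.

\begin{prop}\label{key}
Let $f\in\B_0$ and $T>0$, and let $v$ be a supersolution of \eqref{ls} with $v(\cdot,0)\ge f$. There is $C$ such that
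\[
H(h)^jf\le v(\cdot,jh)+\frac{C}{\log(1/h)}\qquad\text{for } 0<h\le\tfrac12,\ jh\le T.
\]
\end{prop}

When the variables are doubled, the two horizontal gradients that arise have the form $(\lambda\pm\Omega)z$ with $\Omega$ skew-symmetric. We couple the two points by the Cayley transform $(\lambda-\Omega)(\lambda+\Omega)^{-1}$, and the leading second order terms then cancel exactly. Letting $\lambda$ vary slowly with $\log|z|$ connects this regime to one in which $\lambda$ is small and the direction of the gradient is irrelevant.

As in \cite{BC}, which builds on \cite{D}, uniqueness follows from an error estimate.

\begin{teor}\label{COMP}
Let $f\in\B$. If $u$ is a subsolution and $v$ a supersolution of \eqref{ls} with $u(\cdot,0)\le f\le v(\cdot,0)$, then $u\le v$. Equation \eqref{ls} has exactly one solution with initial datum $f$.
\end{teor}

Our main result is the following.

\begin{teor}\label{MAIN}
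Let $\G$ be any Carnot group, $f\in\B$, and $u$ the solution of \eqref{ls} with datum $f$. For every $T>0$,
\[
u(x,t)=\lim_{j\to\infty}H(t/j)^jf(x)\quad\text{uniformly on }\G\times[0,T].
\]
If $f\in\B_0$, there is $C=C(\G,f,T)$ such that
\[
\sup_{\G\times[0,T]}\big|H(t/j)^jf(x)-u(x,t)\big|\le \frac{C}{\log j}\qquad (j\ge2).
\]
\end{teor}

Every compact set $\Sigma$ equals $\{f\ge0\}$ for some $f\in\B_0$. The theorem then places $\mathcal H(t/j)^j\Sigma$ between the sets $\{u(\cdot,t)\ge\pm C/\log j\}$. In Section 5 we show that the logarithm cannot be improved.

\begin{teor}\label{SHARP}
In $\mathbb H^1$ there are a smooth $f$, bounded together with all its left-invariant derivatives, and $c>0$ such that
\[
H(1/j)^jf(0)-u(0,1)\ge c/\log j\qquad(j\ge9).
\]
\end{teor}

In Section 6 we return to graphs. The next result contains the main theorem of \cite{CCS}, since continuous periodic functions are bounded and uniformly continuous.

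\begin{teor}\label{GRAPH}
Let $\G$ be any Carnot group and let $f$ be bounded and uniformly continuous. Then \eqref{gr} has exactly one solution $u$ with datum $f$, and $H_{\rm gr}(t/j)^jf\to u(\cdot,t)$ uniformly on $\G\times[0,T]$ for every $T$.
\end{teor}

\begin{rem}
For $r\ge3$ we do not know whether Theorems \ref{COMP} and \ref{MAIN} hold for all bounded uniformly continuous data. The condition at infinity is used to keep the contact points in a fixed compact set.
\end{rem}

\section{The time-step operator as a median}

Let $\Gamma$ be the heat kernel of $\Delta_0$ at time $1$. It is an even Schwartz function of integral one \cite[Chapter 1]{FS}, and it is strictly positive \cite[Chapter IV]{VSC}. If $Z$ is a random variable with density $\Gamma$, then $e^{h\Delta_0}f(x)=\mathbb E f(x\,\delta_{\sqrt h}Z)$. Since $\Delta_0$ acts as the Euclidean Laplacian on functions of $x^{(1)}$, the vector $Z^{(1)}$ is a centered Gaussian with covariance $2I$.

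With $\med Y=\max\{c:\PP(Y\ge c)\ge1/2\}$ we obtain the median form of the algorithm, well known in the Euclidean case:
\[
H(h)f(x)=\med f(x\,\delta_{\sqrt h}Z).
\]
For continuous $f$ the law of $f(x\,\delta_{\sqrt h}Z)$ is supported on an interval, so its median is unique. Hence $H(h)$ preserves order and commutes with left translations, with $f\mapsto-f$, and with composition by continuous nondecreasing functions. In particular it commutes with constants and is a contraction for the sup norm. The superlevel sets of $H(h)f$ and of $H(h)(-f)$ are closed, so $H(h)f$ is continuous.

Put $E(a)=(1+|a|)^3$. In the next lemma and proposition, $C$ depends only on $\G$.

\begin{lemma}\label{median}
Let $\lambda>0$.
\begin{enumerate}
\item[(a)] For every linear form $\ell$ on $\lie$, $\med(\ell(Z)+\lambda E(Z))\le C\lambda$.
\item[(b)] Let $p\in V^1\setminus\{0\}$ and $q(a)=\frac12Sa^{(1)}\cdot a^{(1)}+\xi\cdot a^{(2)}$, with $|S|,|\xi|\le M$. Then
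\[
\med\big(p\cdot Z^{(1)}+q(Z)+\lambda E(Z)\big)\le F(p/|p|,S)+C(\lambda+M^2/|p|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector $e\in\lie$ write $Z=se+Z'$ with $Z'\perp e$. For every measurable $\varsigma$ and every $b>0$,
\begin{equation}\label{slab}
\PP\big(|s-\varsigma(Z')|\le bE(Z)^2\big)\le Cb.
\end{equation}
Indeed, on the shell $2^i\le1+|a|<2^{i+1}$ the corresponding set has volume at most $Cb\,2^{(n+5)i}$, while $\Gamma\le C2^{-(n+6)i}$.

(a) The case $\ell=0$ is clear. By homogeneity we may assume $\ell(Z)=s$, so that $\PP(s\ge0)=1/2$. For $B\ge16$,
\[
\PP(s+\lambda E\ge B\lambda)\le\tfrac12-\PP\big(0\le s<\tfrac{B\lambda}2,\ |Z|\le1\big)+\PP\big(E\ge B,\ |s|\le\tfrac{\lambda}{B} E^2\big).
\]
The subtracted term is at least $C^{-1}\min(1,\lambda)$. By \eqref{slab} and Markov's inequality, the last term is at most $C\min(1,\lambda)/B$. For large $B$ the right-hand side is less than $1/2$.

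(b) Let $e=p/|p|$ and $\lambda'=\lambda+M^2/|p|$, and let $B\ge1$ be a constant to be fixed. If $B\lambda'\ge M$, the claim follows from (a), because $|q|\le CME$ and $|F(e,S)|\le CM$. Assume then $B\lambda'<M$, and set
\[
c=F(e,S)+B\lambda',\qquad \varsigma(Z')=(c-q(Z'))/|p|.
\]
Thus $|\varsigma(Z')|\le CME(Z')/|p|$. Here and below $C$ is independent of $B$.

Suppose that $|p|s+q(Z)+\lambda E\ge c$ but $s<\varsigma$. Then
\[
0<|p|(\varsigma-s)\le q(Z)-q(Z')+\lambda E.
\]
The right-hand side is at most $CME$, so $|s|\le CME/|p|$. Since $|q(Z)-q(Z')|\le CM|s|E$, we obtain $\varsigma-s\le C\lambda'E^2/|p|$. By \eqref{slab} this event has probability at most $C\lambda'/|p|$.

On the other hand, the rapid decay of $\nabla\Gamma$ gives
\[
\PP(s\ge\varsigma)=\frac12-\int_{e^\perp}\int_0^{\varsigma(a)}\Gamma(se+a)\,ds\,da
=\frac12-\int_{e^\perp}\varsigma\,\Gamma\,da+O\Big(\frac{M^2}{|p|^2}\Big).
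\]
As $\Gamma$ is even and $Z^{(1)}$ is Gaussian, $\int_{e^\perp}\Gamma=(4\pi)^{-1/2}$ and $\int_{e^\perp}q\,\Gamma=(4\pi)^{-1/2}F(e,S)$. Altogether
\[
\PP\big(|p|s+q(Z)+\lambda E\ge c\big)\le\tfrac12-\big((4\pi)^{-1/2}B-C\big)\lambda'/|p|,
\]
which is less than $1/2$ for large $B$.
\end{proof}

\begin{prop}\label{cons}
Let $U$ be continuous, with $U(xa)\le U(x)+M(1+|a|)$ for all $a$. Suppose that $U(xa)\le\phi(a)$ for $|a|\le1$, where the derivatives of $\phi$ of orders $1,2,3$ are bounded by $M$. Let $p$ and $S$ be the gradient and Hessian of $\phi|_{V^1}$ at $0$, and let $0<h\le1$.
\begin{enumerate}
\item[(a)] If $S\le\lambda I$ with $\lambda\ge0$, then $H(h)U(x)\le\phi(0)+C\lambda h+CMh^{3/2}$.
\item[(b)] If $p\ne0$, then $H(h)U(x)\le\phi(0)+hF(p/|p|,S)+C(M+M^2/|p|)h^{3/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi$ be the gradient of $\phi|_{V^2}$ at $0$, and define $q$ as in Lemma \ref{median}. For $a=\delta_{\sqrt h}Z$ we have
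\[
U(xa)\le\phi(0)+\sqrt h\,p\cdot Z^{(1)}+hq(Z)+CMh^{3/2}E(Z).
\]
If $|a|\le1$ this is Taylor's formula. If $|a|>1$ it follows from the growth assumption and from $|a|^3\le h^{3/2}E(Z)$. Divide by $h$ and apply Lemma \ref{median}.
\end{proof}

We also use the stratified Taylor inequality \cite[Chapter 1]{FS}: if $|X_iX_j\phi|\le K$ on $\G$ for all $i,j\le m$, then $|\phi(xa)-\phi(x)-\nabla_0\phi(x)\cdot a^{(1)}|\le CK|a|_0^2$. With Lemma \ref{median}(a) it yields
\begin{equation}\label{rough}
|H(h)\phi-\phi|\le CKh.
\end{equation}

\begin{lemma}\label{barrier}
Let $f$ be Lipschitz with constant $L$, and put $U_j=H(h)^jf$.
\begin{enumerate}
\item[(a)] One has $|U_j-f|\le CL\sqrt{jh}$ for $jh\le1$. If $f$ is bounded and $v$ is a supersolution of \eqref{ls} or \eqref{gr} with $v(\cdot,0)\ge f$, then $v\ge f-CL\sqrt t$ for $t\le1$.
\item[(b)] Let $f$ have compact support, and let $v$ be a supersolution of \eqref{ls} with $v(\cdot,0)\ge f$. For each $T$ there is a compact set, independent of $h$, outside which $U_j\le0$ for $jh\le T$ and $v\ge0$ for $t\le T$.
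\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $0<d\le1$ let $f_d(x)=\int f(y)\eta_d(y^{-1}x)\,dy$, where $\eta_d$ is a mollifier rescaled by $\delta_d$. Then $|f_d-f|\le CLd$ and $|X_iX_kf_d|\le CL/d$ for $i,k\le m$. Iterating \eqref{rough} gives $|U_j-f|\le CL(d+jh/d)$, and we take $d=\sqrt{jh}$.

For $\alpha>0$ the function $v-f_d+C'Lt/d+\alpha(\beta+C't)$ attains its minimum. If $C'=C'(\G)$ is large, Definition \ref{visc} forces the minimum to occur at $t=0$. Let $\alpha\to0$ and take $d=\sqrt t$.

(b) Let $\Theta$ be smooth and unbounded, with $\Theta=0$ on $(-\infty,0]$ and $\Theta'>0$ on $(0,\infty)$. Put
\[
b(x,t)=\Theta\big(\beta(\bar x^{-1}x)-1+C'(t-T)\big).
\]
Then $b(\bar x,t)=0$ for $t\le T$, and $|f|\le b(\cdot,0)$ when $\bar x$ lies outside a large compact set. For large $C'$, applying \eqref{rough} to $\beta$ gives $U_j\le b(\cdot,jh)$.

Next, $v+b+\alpha t$ attains its minimum. Suppose it does so at a positive time. The term $\Theta''\nabla_0\beta\otimes\nabla_0\beta$ in $\nabla_0^2b$ contributes nothing to $F$: either it vanishes or $\nu$ is a unit vector parallel to $\nabla_0\beta$. Hence $-C'\Theta'-\alpha\ge-C\Theta'$, which is false for large $C'$. Letting $\alpha\to0$ gives $v\ge-b$.
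\end{proof}

\section{Smooth approximation of supersolutions}

Let $v$ be a supersolution of \eqref{ls} or \eqref{gr}, extended by $v(\cdot,s)=v(\cdot,0)$ for $s<0$. As in \cite{W}, we regularize along left translations. For $0<\kappa,\tau\le1$ set
\begin{equation}\label{infconv}
w(y,t)=\inf_{a\in\G,\ s\in\R}\Big\{v(ay,s)+\frac{|a|^2}{2\kappa}+\frac{(t-s)^2}{2\tau}\Big\}.
\end{equation}
With $C$ depending on $\G$ and $\sup|v|$, the following standard facts hold.
\begin{itemize}
\item One has $\inf v\le w\le v$, and the infimum is attained with $|a|\le C\sqrt\kappa$ and $|s-t|\le C\sqrt\tau$. Moreover $|\p_tw|\le C/\sqrt\tau$ and $\p_t^2w\le1/\tau$.
\item The function $w$ is a supersolution for $t>C\sqrt\tau$, because the equation is invariant under left translations and time translations.
\item On $\{|y|\le R\}$, $R\ge1$, the Euclidean Lipschitz and semiconcavity constants of $w$ are at most $CR^{c}(\kappa^{-1}+\tau^{-1})$, with $c=c(\G)$. To see this, take $y'=ay$ as the variable in \eqref{infconv} and note that $|y'y^{-1}|^2$ is a polynomial.
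\end{itemize}

Let $w_\rho$ be the Euclidean convolution of $w$, in $(y,t)$, with an even nonnegative mollifier supported in the ball of radius $\rho$. The use of mollification in error estimates goes back to Krylov \cite{K}, for convex equations. Our equation is not convex, but it is almost linear near a contact point. Below $D$ denotes Euclidean derivatives in $(y,t)$.

\begin{lemma}\label{moll}
There are $N\ge2$ and $K_0$, depending only on $\G$, with the following property. Let $K\ge K_0$, $\rho=K^{-N}$, and $P_0=(y_0,t_0)$ with $|y_0|\le K$. On the ball $B(P_0,2/K)$ let $w$ be a $K$-Lipschitz supersolution of \eqref{ls} with $D^2w\le KI$, and let $\varphi$ be smooth with derivatives of orders $1,2,3$ bounded by $K$. If $w_\rho-\varphi$ attains its minimum over $\overline B(P_0,1/K)$ at $P_0$, then at $P_0$:
\begin{enumerate}
\item[(a)] if $\nabla_0^2\varphi\ge-\lambda I$ with $\lambda\ge0$, then $\p_tw_\rho\ge-m\lambda-1/K$;
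\item[(b)] if $|\nabla_0w_\rho|\ge1/K$, then $\p_tw_\rho\ge F\big(\nabla_0w_\rho/|\nabla_0w_\rho|,\nabla_0^2w_\rho\big)-1/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The letter $c$ denotes exponents that depend only on $\G$, and not on $N$. Near $y_0$ the coefficients of the $X_i$ and their derivatives are bounded by $K^c$.

(a) Since $|w-w_\rho|\le K\rho$, the function $w-\varphi+\rho^{1/4}|P-P_0|^2$ has a local minimum at a point $P$ with $|P-P_0|^2\le2K\rho^{3/4}$. Definition \ref{visc} at $P$ gives $\p_t\varphi(P_0)\ge-m\lambda-K^c\rho^{1/4}$. It remains to note that $\p_t\varphi(P_0)=\p_tw_\rho(P_0)$ and to take $N$ large.

(b) Let $l$ be the first order Taylor polynomial of $w_\rho$ at $P_0$. The function $\tilde w=w-l-\frac K2|P-P_0|^2$ is concave. By Jensen's inequality and the contact condition, $\tilde w\ge\tilde w_\rho\ge-CK\rho^2$ on $B(P_0,4\rho)$. Since $\tilde w_\rho(P_0)\le0$, there is $P_1\in B(P_0,\rho)$ with $\tilde w(P_1)\le0$. For $P\in B(P_0,2\rho)$, concavity gives
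\[
\tilde w(P)\le2\tilde w(P_1)-\tilde w(2P_1-P)\le CK\rho^2.
\]
A concave function bounded by $CK\rho^2$ in absolute value on $B(P_0,2\rho)$ has gradient at most $CK\rho$ on $B(P_0,\rho)$. Hence
\begin{equation}\label{pinch}
|Dw-Dw_\rho(P_0)|\le CK\rho\quad\text{a.e. in }B(P_0,\rho).
\end{equation}

Let $\nu_0$ be the direction of $\nabla_0w_\rho(P_0)$. Let $\mathcal L$ be the linear operator $\phi\mapsto F(\nu_0,\nabla_0^2\phi)$ with its coefficients frozen at $y_0$. By Alexandrov's theorem $w$ is twice differentiable almost everywhere, and at such points the supersolution inequality holds for the pointwise derivatives. By \eqref{pinch}, $\nabla_0w\neq0$ there and
\begin{equation}\label{ae}
\p_tw\ge\mathcal Lw-K^c\rho\,(1+|D^2w|)\quad\text{a.e. in }B(P_0,\rho).
\end{equation}

We average \eqref{ae} against the mollifier. The singular part of the distributional Hessian of $w$ is nonpositive, so the average of $\mathcal Lw$ is at least $\mathcal Lw_\rho(P_0)$. For the same reason, and since $|D^2w|\le CK-\tr D^2w$, the average of $|D^2w|$ is at most $CK-\tr D^2w_\rho(P_0)$. By the contact condition this is at most $CK$. Therefore $\p_tw_\rho(P_0)\ge\mathcal Lw_\rho(P_0)-K^c\rho$, which proves (b) for large $N$.
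\end{proof}

\section{Doubling of variables near characteristic points}

Let $\lie'=V^2\oplus\dots\oplus V^r$, which is a normal subgroup of $\G$. For $x,y\in\G$ there is a unique decomposition
\[
x=k\,y\,z,\qquad z=x^{(1)}-y^{(1)}\in V^1,\quad k\in\lie'.
\]
For small $\e>0$ put $\gamma=\pi/(2\log(1/\e))$. Let $\Lambda:[0,\infty)\to[0,\infty)$ be the inverse of the increasing function
\[
\lambda\mapsto\e^5\lambda\exp(\gamma^{-1}\arctan\lambda).
\]
Our penalization is
\[
\Phi(x,y)=g(z)+\frac{|k|^2}{2\e},\qquad g(z)=\frac12\int_0^{|z|^2}\Lambda(s)\,ds.
\]
The function $g$ is smooth. On $\{|z|\le3\}$ its derivatives up to order three are bounded by a fixed power of $1/\e$.

Write $\lambda=\Lambda(|z|^2)$. The exponential factor above lies in $[1,1/\e]$, so
\begin{equation}\label{gsize}
\e^5\lambda\le|z|^2\le\e^4\lambda,\qquad g(z)\ge|z|^4/(4\e^4).
\end{equation}
Logarithmic differentiation gives $s\Lambda'(s)=\big(\Lambda^{-1}+\gamma^{-1}(1+\Lambda^2)^{-1}\big)^{-1}$, where $\Lambda^{-1}$ means $1/\Lambda(s)$. Hence
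\begin{equation}\label{ghess}
\nabla g=\lambda z,\qquad\lambda I\le D^2g\le(\lambda+\mu)I,\qquad\mu:=2\min\{\lambda,\gamma(1+\lambda^2)\}.
\end{equation}

Fix $x,y$ and consider the function $(\xi,\zeta)\mapsto\Phi(x\xi,y\zeta)$ on $V^1\times V^1$. We denote its gradient at the origin by $(p,-p')$ and its Hessian quadratic form by $\Q(\xi,\zeta)$.

\begin{lemma}\label{cayley}
Suppose that $|z|,|k|\le C_1\e$ and that the restriction of $\Ad_y$ to $\lie'$ has norm at most $C_1$. There is $C=C(\G,C_1)$ such that the following holds for small $\e$.
\begin{enumerate}
\item[(a)] If $\lambda\le\gamma$, then $\Q(\xi,0)\le C\gamma|\xi|^2$ and $\Q(0,\zeta)\le C\gamma|\zeta|^2$.
\item[(b)] If $\lambda>\gamma$ and $|p''-p'|\le\e^5$, then $|p|,|p''|\ge\e^3$, and there is an orthogonal map $R$ of $V^1$ such that
\[
R\frac p{|p|}=\frac{p''}{|p''|},\qquad\Q(\xi,R\xi)\le C\gamma|\xi|^2\quad\text{for all }\xi.
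\]
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1.} For the pair $(x\xi,y\zeta)$, the elements $z$ and $k$ are replaced by $z+\xi-\zeta$ and by the group product $k\Ad_y b$, where
\[
b=z\,\xi\,(z+\xi-\zeta)^{-1}\zeta^{-1}\in\lie'.
\]
This element vanishes for $\xi=\zeta=0$. By the Baker-Campbell-Hausdorff formula,
\[
b=\tfrac12[z,\xi+\zeta]+\tfrac12[\xi,\zeta]+\text{(terms of degree $\ge3$ in $z,\xi,\zeta$)}.
\]
At $b=0$ the function $b\mapsto|k\Ad_yb|^2/(2\e)$ has a differential $\ell$ with $|\ell|\le C$, and a Hessian bounded by $C/\e$. Define a skew-symmetric matrix by $\Omega\xi\cdot\zeta=\frac12\ell([\xi,\zeta])$, so that $|\Omega|\le C$. The chain rule and $|z|\le C_1\e$ give
\begin{gather}
p=(\lambda+\Omega)z+O(|z|^2),\qquad p'=(\lambda-\Omega)z+O(|z|^2),\label{grads}\\
\Q(\xi,\zeta)=D^2g\,(\xi-\zeta)\cdot(\xi-\zeta)+2\Omega\xi\cdot\zeta+O(\e)(|\xi|^2+|\zeta|^2).\label{form}
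\end{gather}
Part (a) follows from \eqref{ghess} and \eqref{form}.

{\bf Step 2.} Let $\lambda>\gamma$, and consider the orthogonal map $R_0=(\lambda-\Omega)(\lambda+\Omega)^{-1}$. Write $\xi=(\lambda+\Omega)e$ and $\zeta=R_0\xi=(\lambda-\Omega)e$. Then $\xi-\zeta=2\Omega e$, and by skew-symmetry
\[
2\Omega\xi\cdot\zeta=-4\Omega\xi\cdot\Omega e=-4\lambda|\Omega e|^2=-\lambda|\xi-\zeta|^2.
\]
This cancels the contribution of $\lambda I$ in \eqref{form}. Furthermore $|\xi|^2=\lambda^2|e|^2+|\Omega e|^2$, so
\[
|\xi-\zeta|^2\le\frac{4|\Omega|^2}{\lambda^2+|\Omega|^2}|\xi|^2\le\frac C{1+\lambda^2}|\xi|^2.
\]
Since $\mu\le2\gamma(1+\lambda^2)$, we obtain $\Q(\xi,R_0\xi)\le C\gamma|\xi|^2$.

{\bf Step 3.} By \eqref{gsize}, $|z|\ge\e^{5/2}\gamma^{1/2}$. Thus $|(\lambda\pm\Omega)z|\ge\lambda|z|\ge2\e^3$. By \eqref{grads}, both $R_0p$ and $p''$ differ from $(\lambda-\Omega)z$ by a relative error of at most
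\[
C\,\frac{|z|^2+\e^5}{\lambda|z|}\le\frac{C\e}{\lambda}\le\frac{C\e}\gamma.
\]
Hence $|p|,|p''|\ge\e^3$. Composing $R_0$ with a small rotation, we find $R$ mapping $p/|p|$ to $p''/|p''|$ with $|R-R_0|\le C\e/\lambda$. The form $\Q$ has norm at most $C(1+\lambda)$. Replacing $R_0$ by $R$ therefore changes $\Q(\xi,R_0\xi)$ by at most $C\e\gamma^{-1}|\xi|^2\le C\gamma|\xi|^2$.
\end{proof}

\medskip
\noindent{\bf Proof of Proposition \ref{key}.}
Constants may depend on $\G$, $T$, $\sup|f|$, $\sup|v|$, the Lipschitz constant of $f$ and, if $r\ge3$, a compact set outside which $f$ is constant. It suffices to treat small $h$. Write $U_j=H(h)^jf$, and fix the point $\bar x$ at which the estimate is to be proved.

If $r\le2$, a left translation reduces us to $\bar x=0$. If $r\ge3$, we subtract a constant so that $f$ has compact support, and by Lemma \ref{barrier}(b) we may assume $|\bar x|\le C$. In both cases
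\begin{equation}\label{lip}
|U_j(kx)-U_j(x)|\le C|k|\qquad(k\in\lie',\ x\in\G,\ j\ge0).
\end{equation}
For $j=0$ this follows from $kx=x\Ad_{x^{-1}}k$, since either $k$ is central or $f$ has compact support. It propagates to all $j$ because $H(h)$ is a contraction that commutes with left translations.

{\bf Step 1. The parameters.}
We take $\kappa=\e^{N_1}$, $K=\e^{-N_2}$ and $h=\e^{N_3}$. The exponents depend only on $\G$ and are chosen in this order. Let $w$ be given by \eqref{infconv} with $\tau=\kappa$, and let $\rho=K^{-N}$ as in Lemma \ref{moll}.

Choose $N_1\ge4$ so that $|\Ad_{y^{-1}}a|\le\e$ whenever $|y|\le\e^{-7r}$ and $|a|\le\kappa^{1/3}$. Choose $N_2\ge7r$ so that, for small $\e$, on the region $|y|\le\e^{-7r}+1$, $|t|\le T+2$, the number $K$ bounds the Lipschitz and semiconcavity constants of $w$ and the first three derivatives of the function $\varphi$ of Step 3. This is possible because all these quantities are bounded by powers of $1/\e$. In particular $|w_\rho-w|\le\e$ for $|y|\le\e^{-7r}$, $|t|\le T+1$. The exponent $N_3$ is chosen in Step 3.

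With a constant $C_0$ to be fixed, define for $x,y\in\G$, $t\in\R$ and $0\le jh\le T$
\[
\Psi(x,j,y,t)=U_j(x)-w_\rho(y,t)-\Phi(x,y)-\frac{(t-jh)^2}{2\e^3}-\e^6\beta(y)-C_0\gamma jh.
\]
We claim that $\sup\Psi\le C\sqrt\e$. Evaluating at $(\bar x,j,\bar x,jh)$ then gives $U_j(\bar x)\le v(\bar x,jh)+C\gamma$. This is the assertion, since $\gamma=\pi N_3/(2\log(1/h))$.

{\bf Step 2. The maximum point.}
The supremum is attained at some $(x_0,j_0,y_0,t_0)$, and we may assume that it is positive. Write $x_0=ky_0z$. In what follows the constants are independent of $C_0$.

Since $U_j$ and $w_\rho$ are bounded, \eqref{gsize} and the other penalty terms give
\[
|z|\le C\e,\qquad|t_0-j_0h|\le C\e^{3/2},\qquad|y_0|\le\e^{-7r}.
\]
Replacing $x_0$ by $k^{-1}x_0$ and using \eqref{lip} gives $|k|^2/(2\e)\le C|k|$, so $|k|\le C\e$.

If $r\le2$, then $\Ad_{y_0}$ is the identity on $\lie'$. If $r\ge3$, positivity of $\Psi$ implies that $U_{j_0}(x_0)>0$ or $w_\rho(y_0,t_0)<0$. In the latter case $v(ay,s)<0$ for some $|a|\le1$, $|y-y_0|\le1$ and $s\le T+3$. Either way Lemma \ref{barrier}(b) gives $|y_0|\le C$. Thus Lemma \ref{cayley} applies at $(x_0,y_0)$.

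Suppose $j_0h\le\e$. Lemma \ref{barrier}(a) and the choice of $N_1$ yield
\[
U_{j_0}(x_0)\le f(x_0)+C\sqrt\e,\qquad w_\rho(y_0,t_0)\ge f(y_0)-C\sqrt\e.
\]
Also $|f(x_0)-f(y_0)|\le C(|k|+|z|)\le C\e$, so the claim holds in this case.

{\bf Step 3. The case $j_0h>\e$ is impossible.}
In this case $t_0\ge\e/2$. Lemma \ref{moll} applies at $P_0=(y_0,t_0)$ with
\[
\varphi(y,t)=-\Phi(x_0,y)-\frac{(t-j_0h)^2}{2\e^3}-\e^6\beta(y).
\]
Put $\chi=w_\rho(\cdot,t_0)+\e^6\beta$. The first order conditions in $(y,t)$ read
\[
\nabla_0\chi(y_0)=p',\qquad\p_tw_\rho(P_0)=-(t_0-j_0h)/\e^3.
\]
In particular $p'':=\nabla_0w_\rho(P_0)$ satisfies $|p''-p'|\le\e^5$.

Let $R=0$ if $\lambda\le\gamma$, and otherwise let $R$ be given by Lemma \ref{cayley}(b). Set $y(a)=y_0\,(Ra^{(1)})$ and
\[
\phi(a)=\chi(y(a))-\chi(y_0)+\Phi(x_0a,y(a))-\Phi(x_0,y_0).
\]
The restriction of $\phi$ to $V^1$ has gradient $R^Tp'+p-R^Tp'=p$ at $0$. Its Hessian there is the form
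\[
\xi\mapsto\nabla_0^2\chi(y_0)R\xi\cdot R\xi+\Q(\xi,R\xi).
\]
Comparing $\Psi(x_0a,j_0-1,y(a),t_0)$ with the maximum, we find
\begin{equation}\label{touch}
U_{j_0-1}(x_0a)\le U_{j_0}(x_0)+\phi(a)-h\big(\p_tw_\rho(P_0)+C_0\gamma\big)+h^2\e^{-3}.
\end{equation}

The hypotheses of Proposition \ref{cons} hold with $M$ equal to a power of $1/\e$ whose exponent depends only on $\G$, $N_1$ and $N_2$. Choose $N_3$ so that $M^2\e^{-3}\sqrt h\le\e$. We apply that proposition to \eqref{touch}, recalling that $H(h)U_{j_0-1}=U_{j_0}$.

If $\lambda\le\gamma$, Proposition \ref{cons}(a) and Lemma \ref{cayley}(a) give
\[
\p_tw_\rho(P_0)+C_0\gamma\le C\gamma.
\]
Also $\nabla_0^2\varphi(P_0)\ge-C\gamma I$, so Lemma \ref{moll}(a) gives $\p_tw_\rho(P_0)\ge-C\gamma$.

If $\lambda>\gamma$, we use the identity $F(\nu,R^TSR)=F(R\nu,S)$. Proposition \ref{cons}(b) and Lemma \ref{cayley}(b) give
\[
\p_tw_\rho(P_0)+C_0\gamma\le F\big(p''/|p''|,\nabla_0^2w_\rho(P_0)\big)+C\gamma.
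\]
By Lemma \ref{moll}(b) the right-hand side is at most $\p_tw_\rho(P_0)+C\gamma$.

In both cases $C_0\le C$, with $C$ independent of $C_0$. Choosing $C_0$ larger gives a contradiction. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{COMP}.}
Let $f\in\B_0$. Apply Proposition \ref{key} to $(f,v)$ and to $(-f,-u)$ with $h=t/j$. For large $j$ this gives
\begin{equation}\label{sandwich}
u(\cdot,t)-\frac C{\log j}\le H(t/j)^jf\le v(\cdot,t)+\frac C{\log j}\qquad(t\le T).
\end{equation}
Letting $j\to\infty$ we get $u\le v$. For $f\in\B$, choose $f'\in\B_0$ with $|f-f'|\le\alpha$, compare $u-\alpha$ with $v+\alpha$, and let $\alpha\to0$.

For existence, first let $f\in\B_0$ be smooth with bounded left-invariant derivatives. For large $C$, the function $\max(f-Ct,\inf f)$ is a subsolution and $\min(f+Ct,\sup f)$ is a supersolution. Perron's method \cite[Section 2.4]{G} provides a function between them whose upper semicontinuous envelope is a subsolution and whose lower semicontinuous envelope is a supersolution, even with $|\nu|=1$ at singular points. By comparison the two envelopes agree.

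Comparison also shows that the solution depends contractively on $f$. Uniform limits of solutions are solutions, so existence follows for all $f\in\B$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{MAIN}.}
For $f\in\B_0$ take $v=u$ in \eqref{sandwich}, enlarging $C$ to cover small $j$. The general case follows by density, since both $H(h)$ and the solution operator are contractions. \qed

\section{Diffusion along a characteristic line}

In $\mathbb H^1$ we use coordinates in which $(xa)_3=x_3+a_3+\frac12(x_1a_2-x_2a_1)$. Consider
\[
\phi_c(x)=x_3-\tfrac12x_1x_2+cx_2^2.
\]
Its level sets are ruled minimal surfaces with a characteristic line at $x_2=0$, of the kind that appears in Pauls' non-uniqueness example \cite{P}. A direct computation gives
\begin{equation}\label{incr}
\phi_c(xa)-\phi_c(x)=a_3-(x_2+\tfrac12a_2)(a_1-2ca_2).
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{SHARP}.}
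Let $f=\tanh\psi$ with $\psi=\phi_3/\sqrt{1+x_2^2}$. Each left-invariant derivative of $\psi$ is $O(1+|\psi|)$, so all left-invariant derivatives of $f$ are bounded.

{\bf Step 1. The solution does not rise at the origin.}
Let $\Theta\ge\max(\tanh,0)$ be smooth and bounded. By \eqref{incr}, $v=\Theta(\phi_3)$ is annihilated by $6X_1+X_2$. If $\nu$ is a unit vector orthogonal to $(6,1)$, then $\nabla_0v$ is parallel to $\nu$ and $F(\nu,\nabla_0^2v)=0$. Thus $v$ is a stationary solution, and $f\le v$. Theorem \ref{COMP} gives $u(0,1)\le\Theta(0)$, and $\Theta(0)$ can be taken arbitrarily small. Hence $u(0,1)\le0$.

{\bf Step 2. A rising barrier for the algorithm.}
Let $h\le1/9$ and $\sigma=1/\log(4/h)$. Define a convex function $q$ on $[0,\infty)$ by
\[
q(0)=0,\qquad q'(s)=1+\sigma\log\frac{\min\{\max\{s,h\},4\}}h\in[1,2].
\]
For a constant $c_1\in(0,1/4]$ and $ih\le1$, put
\[
b_i(x)=x_3-\tfrac12x_1x_2+q(x_2^2)+c_1\sigma ih\,(1-x_2^2).
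\]
We claim that $H(h)b_i\ge b_{i+1}$ if $c_1$ is small, independently of $h$.

Fix $x$ and set $c=q'(x_2^2)-c_1\sigma ih\in[3/4,2]$, $\omega=\sqrt{1+4c^2}$ and $e=x_2/\sqrt h$. Introduce the rotated coordinates
\[
A=(Z_1-2cZ_2)/\omega,\qquad B=(2cZ_1+Z_2)/\omega.
\]
With $s=x_2^2$ and $s'=(x_2+\sqrt hZ_2)^2$, formula \eqref{incr} yields
\[
h^{-1}\big(b_i(x\,\delta_{\sqrt h}Z)-b_i(x)\big)=Y_0+Y_1,
\]
where
\[
Y_0=Z_3-(\omega e+\tfrac12B)A,\qquad Y_1=cA^2+\frac{q(s')-q(s)-q'(s)(s'-s)}h\ge0.
\]
The map $(A,B,Z_3)\mapsto(-A,B,-Z_3)$ is an automorphism preserving $\Delta_0$, hence $\Gamma$. So $Y_0$ is symmetric and $\med(Y_0+Y_1)\ge0$. This proves the claim for $|x_2|\ge1$.

For $|x_2|<1$ it suffices to show that $\PP(Y_0+Y_1\ge c_1\sigma)\ge1/2$. Assume $x_2\ge0$; the other case is identical after changing the sign of $Z_2$ in what follows. Since $\Gamma$ is a Schwartz function, the density of $Y_0$ at any $y$ is at most
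\begin{multline*}
C\iint\frac{dA\,dB}{(1+|A|)^3(1+|B|)^3(1+|y+(\omega e+B/2)A|)^3}\\
\le C\int\frac{dB}{(1+|B|)^3(1+|\omega e+B/2|)}\le\frac C{1+|e|}.
\end{multline*}
Suppose $2\le Z_2\le3$, and put $s''=(x_2+\sqrt h)^2$. Then $s\le s''$ and $[s'',s']\subset[h,4]$, and $q''\ge\sigma/s'$ on this interval. Therefore
\[
Y_1\ge\frac{\sigma(s'-s'')^2}{2hs'}\ge\frac{\sigma(\sqrt{s'}-\sqrt{s''})^2}{2h}\ge\frac\sigma2.
\]
Consider the event
\[
2\le Z_2\le3,\qquad|A|\le\frac1{1+|e|},\qquad-\frac\sigma4<Y_0<0.
\]
On it $Y_0+Y_1\ge\sigma/4$, and $|Z|$ is bounded by an absolute constant. As $\Gamma>0$, its probability is at least $c_2\sigma/(1+|e|)$ with an absolute $c_2>0$. It is disjoint from $\{Y_0\ge c_1\sigma\}$, so
\[
\PP(Y_0+Y_1\ge c_1\sigma)\ge\frac12+\frac{(c_2-Cc_1)\sigma}{1+|e|}\ge\frac12
\]
for small $c_1$. The claim follows.

{\bf Step 3. Conclusion.}
Take $h=1/j$. By Step 2, $H(h)^jb_0(0)\ge b_j(0)=c_1\sigma$. Wherever $b_0\ge c_1\sigma$ we have
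\[
\phi_3\ge b_0+x_2^2\ge c_1\sigma\sqrt{1+x_2^2}.
\]
Thus $\{b_0\ge c_1\sigma\}\subset\{f\ge\tanh(c_1\sigma)\}$. Since $\mathcal H(h)$ preserves inclusions, $H(1/j)^jf(0)\ge\tanh(c_1/\log(4j))$. Together with Step 1 this completes the proof. \qed

\section{Mean curvature flow of non-periodic graphs}

A comparison principle for continuous solutions of \eqref{gr} is given in \cite{CC}. We need one for semicontinuous functions, and we prove it independently by an energy argument. The identity \eqref{normals} below is familiar from the error analysis of graph flows \cite{DD}, and the passage from viscosity to weak solutions follows \cite{JJ}.

\begin{prop}\label{grcomp}
Let $f$ be bounded and uniformly continuous. If $u$ is a subsolution and $v$ a supersolution of \eqref{gr} with $u(\cdot,0)\le f\le v(\cdot,0)$, then $u\le v$.
\end{prop}

\begin{proof}
By approximation we may assume that $f$ is Lipschitz. If the assertion fails, there is $\sigma\in(0,1)$ with $\sup(u-v-\sigma t)>4\sigma$.

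{\bf Step 1.} Let $\tau$ be small, $R$ large and $\kappa=R^{-N}$. Let $\bar v$ and $-\bar u$ be the regularizations \eqref{infconv} of $v$ and $-u$. On $\G\times[0,\infty)$ put
\[
\psi=\bar u-\bar v-\sigma t-\beta/R.
\]
For large $R$ its maximum $M$ exceeds $3\sigma$, and $\{\psi\ge0\}\subset\{\beta\le CR,\ t\le C\}$. Fix $N$ so that $|\Ad_{x^{-1}}a|\le1/R$ on the latter set whenever $|a|\le C\sqrt\kappa$. By Lemma \ref{barrier}(a),
\[
\psi\le C\tau^{1/6}+C/R\qquad\text{for }t\le\tau^{1/3}.
\]
Fix $\tau$ so small that this is less than $\sigma$ for large $R$, and that $\bar u,\bar v$ are a subsolution and a supersolution for $t>\tau^{1/3}$. From now on constants $C$ and exponents $c$ are independent of $R$.

Let $\theta=\sigma^2\tau/16$ and $A=\{\psi>M-\theta\}$. The set $A$ is relatively compact in $\{t>\tau^{1/3}\}$ and has volume at most $R^c$. Near $A$ the functions $\bar u,\bar v,\psi$ are $R^c$-Lipschitz, and $|\p_t\bar v|\le C$.

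Since $\p_t^2\psi\ge-2/\tau$, at almost every point of $A$ we have, with $s=\sigma\tau/4$,
\[
M\ge\psi(x,t-s)\ge M-\theta-s\,\p_t\psi-s^2/\tau.
\]
Hence $\p_t\psi\ge-\sigma/2$, that is,
\begin{equation}\label{speed}
\p_t\bar u-\p_t\bar v\ge\sigma/2\quad\text{a.e. in }A.
\end{equation}

{\bf Step 2.} Let $W=\sqrt{1+|\nabla_0\bar u|^2}$ and $W'=\sqrt{1+|\nabla_0\bar v|^2}$. For smooth functions, the right-hand side of \eqref{gr} equals $W\sum_{i\le m}X_i(X_i\bar u/W)$. Consequently, for every Lipschitz $\zeta\ge0$ supported in $\overline A$,
\begin{equation}\label{weak}
\int\frac{\nabla_0\bar u\cdot\nabla_0\zeta+\zeta\,\p_t\bar u}W\le0\le\int\frac{\nabla_0\bar v\cdot\nabla_0\zeta+\zeta\,\p_t\bar v}{W'}.
\end{equation}
To justify the first inequality, integrate by parts with Euclidean mollifications of $\bar u$. Their gradients are bounded and converge almost everywhere. Their Hessians are bounded below and converge almost everywhere to the pointwise Hessian of $\bar u$, which satisfies the subsolution inequality. Fatou's lemma gives the claim. The second inequality is symmetric.

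Let $d$ be the distance between the unit vectors $(-\nabla_0\bar u,1)/W$ and $(-\nabla_0\bar v,1)/W'$. Then $|\nabla_0\bar u/W-\nabla_0\bar v/W'|\le d$, $|1/W-1/W'|\le d$, and
\begin{equation}\label{normals}
\Big(\frac{\nabla_0\bar u}W-\frac{\nabla_0\bar v}{W'}\Big)\cdot(\nabla_0\bar u-\nabla_0\bar v)=\frac{W+W'}2\,d^2.
\end{equation}
Take $\zeta=(e^{R(\psi-M+\theta)}-1)^+$. On $A$ we have $\nabla_0\zeta=(\zeta+1)(R\nabla_0\bar u-R\nabla_0\bar v-\nabla_0\beta)$. Subtracting the inequalities \eqref{weak} and using \eqref{speed} and \eqref{normals}, we obtain
\[
0\ge\int_A\Big[\frac{\sigma\zeta}{2W}+(\zeta+1)\Big(\frac{RWd^2}2-Cd\Big)\Big]\ge\int_A\Big[\frac{\sigma\zeta}{2W}-\frac{C^2(\zeta+1)}{2RW}\Big].
\]
For large $R$ this gives $\int_A\zeta/W\le|A|\le R^c$. However, $W\le R^c$, and $\zeta\ge e^{R\theta/2}-1$ on a ball of radius $R^{-c}$ around a maximum point of $\psi$. This is a contradiction for large $R$.
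\end{proof}

\noindent{\bf Proof of Theorem \ref{GRAPH}.}
In the group $\G\times\R$ one has $H(h)(f-x_{n+1})=H_{\rm gr}(h)f-x_{n+1}$. So $H_{\rm gr}(h)$ is a contraction, and by density and Proposition \ref{grcomp} we may assume that $f$ is Lipschitz. We follow the method of Barles and Souganidis \cite{BS}.

Let $h_i\to0$ and $x_i\in\G$. After passing to a subsequence, $f(x_i\,\cdot)$ converges locally uniformly to a bounded Lipschitz function $f_\infty$. Put $u_i(x,jh_i)=H_{\rm gr}(h_i)^jf(x_ix)$. Let $u^*(x,t)$ and $u_*(x,t)$ be the upper and lower limits of $u_i(x',jh_i)$ as $i\to\infty$ and $(x',jh_i)\to(x,t)$. By Lemma \ref{barrier}(a) in $\G\times\R$, both equal $f_\infty$ at $t=0$.

Suppose that $u^*-\phi$ has a local maximum at $(x,t)$ with $t>0$. We may assume that the maximum is strict and global, and that $\phi\to+\infty$ at infinity. Along a subsequence, $u_i-\phi$ has maximum points $(y_i,j_ih_i)\to(x,t)$. Apply Proposition \ref{cons}(b) in $\G\times\R$ to $u_i(\cdot,(j_i-1)h_i)-x_{n+1}$. Here $p=(\nabla_0\phi,-1)$ has norm at least one, and we get
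\[
\frac{\phi(y_i,j_ih_i)-\phi(y_i,(j_i-1)h_i)}{h_i}\le F\Big(\frac{\nabla_0\phi}{\sqrt{1+|\nabla_0\phi|^2}},\nabla_0^2\phi\Big)(x,t)+o(1).
\]
Thus $u^*$ is a subsolution of \eqref{gr}, and likewise $u_*$ is a supersolution. By Proposition \ref{grcomp} they coincide, so $u_i$ converges locally uniformly to the unique solution with datum $f_\infty$. The choice $x_i=0$ gives the existence of $u$.

For arbitrary $x_i$, the upper and lower limits of the solutions $u(x_ix,t)$ are also a subsolution and a supersolution, and by Lemma \ref{barrier}(a) they have the datum $f_\infty$. These solutions therefore converge to the same limit as $u_i$. Hence
\[
H_{\rm gr}(h_i)^{j_i}f(x_i)-u(x_i,j_ih_i)\to0\qquad\text{whenever }j_ih_i\le T.
\]
As the sequences were arbitrary, the convergence is uniform on $\G\times[0,T]$. \qed

\end{document}
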